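\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Hb}{\mathbf{H}}
\newcommand{\Bb}{\mathbf{B}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Lg}{\operatorname{lg}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\cum}{\operatorname{Cum}}
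\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title{The conformal anomaly of LQG:\\ heat trace, determinant and central charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\gamma\in(0,2)$, and consider unit area Liouville quantum gravity (LQG) on a closed surface of Euler characteristic $\chi$, for instance the quantum sphere. We construct the zeta-regularised determinant of the LQG Laplacian in a weak sense. Our main result is that inserting $-\frac12\log\det$ in the LQG partition function has exactly the effect of differentiating with respect to the central charge. It follows that the David--Distler--Kawai prediction, that weighting by a power of the determinant changes $\gamma$, holds to every order in that power when the spectral cutoffs are removed one at a time. We also obtain the LQG analogue of the McKean--Singer formula: the expected heat trace equals $c_\gamma/t+\chi/(6-3\gamma^4/8)+o(1)$, and the constant term is the one dictated by the KPZ string susceptibility exponent.
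\end{abstract}

\tableofcontents

\section{Introduction, main results and conjectures}

\subsection{Background}

On a closed Riemannian surface $M$, the heat trace of Brownian motion is $|M|/(2\pi t)+\chi/6+O(t)$ as $t\to0$ \cite{MS}. The constant term is the integrated \textbf{conformal anomaly}, which governs how the determinant of the Laplacian depends on the metric. Polyakov \cite{Pol} described a random surface of central charge $\cc$ as a uniform surface weighted by $(\det\Delta)^{-\cc/2}$. David \cite{Dav} and Distler and Kawai \cite{DK} argued that the result is the exponential of a Gaussian free field (GFF), with parameter $\gamma$ given by
\begin{equation}\label{eq:c}
\cc=25-6Q^2,\qquad Q=\frac2\gamma+\frac\gamma2 .
\end{equation}

In the mathematical theory of \textbf{Liouville quantum gravity} (LQG) this ansatz serves as the definition. But an LQG surface has a Laplacian of its own, the generator of Liouville Brownian motion \cite{GRV,Ber15}, so one may ask whether the definition is consistent with Polyakov's. Can the determinant of this operator be defined, and does weighting by its power $-s/2$ move the central charge from $\cc$ to $\cc+s$? Berestycki and Klein \cite{BK} give this question as a motivation for studying the LQG heat trace; see also \cite{Ber25}.

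The closest earlier result is due to Ang, Park, Pfeffer and Sheffield \cite{APPS}. They replace the surface by a smooth one, obtained by projecting the field along a dyadic subdivision, and prove an exact reweighting identity for the determinant of that smooth surface. The spectrum of LQG does not enter their statement. For this spectrum, Berestycki and Wong \cite{BW} proved a Weyl law in planar domains, with constant
\[
c_\gamma=\frac1{\pi(2-\gamma^2/2)},
\]
and \cite{BK} found the exponent of the boundary correction to the expected heat trace. The response of finitely many eigenvalues to a perturbation of the field is studied in \cite{Cai}. A determinant requires the heat trace up to and including its constant term, which these works do not reach.

\medskip We now define the model. Let $M$ be a closed, connected, oriented surface of Euler characteristic $\chi$. Fix a metric $g$ of constant curvature $K$, with distance $d$, volume measure $v$ and area $|M|$. Let $X$ be the GFF on $M$ with zero mean. Its covariance satisfies
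\[
-\Delta_gG(\cdot,y)=2\pi(\delta_y-1/|M|),\qquad G(x,y)=-\log d(x,y)+m(x)+o(1)\quad(y\to x).
\]
For $\gamma\in(0,2)$ let $\mu=\lim_{r\to0}r^{\gamma^2/2}e^{\gamma X_r}v$, where $X_r$ is the circle average. Put $A=\mu(M)$ and $\bar\mu=\mu/A$. The \textbf{unit area LQG} partition function and expectation are
\begin{equation}\label{eq:Z}
Z_\gamma[F]=\frac1\gamma\,\E\big[A^{\kappa}\,\theta(\bar\mu)F(\bar\mu)\big],\qquad \E_\gamma[F]=\frac{Z_\gamma[F]}{Z_\gamma[1]},\qquad \kappa=\frac{Q\chi}{\gamma}.
\end{equation}
If $\chi\le0$ we take $\theta=1$. Then \eqref{eq:Z} is what one obtains by integrating the zero mode of the Liouville path integral at fixed area \cite{DRV,GuRV}; the factor $1/\gamma$ is the Jacobian. On the sphere the M\"obius invariance has to be broken. We fix nonzero smooth functions $\vartheta_1,\vartheta_2,\vartheta_3\ge0$ with disjoint supports and take $\theta=\prod_i\bar\mu(\vartheta_i)$. By Girsanov's theorem the law $\P_\gamma$ is then a mixture of the unit volume measures of \cite{DKRV} with three $\gamma$-insertions. By \cite{AHS} it is an embedding of the unit area \textbf{quantum sphere} of \cite{DMS}.

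Let $0=\lambda_0<\lambda_1\le\dots$ be the eigenvalues of the form $\frac12\int|\nabla f|^2dv$ in $L^2(\bar\mu)$. The heat trace and the zeta function are
\[
\Hb(t)=\sum_{j\ge0}e^{-t\lambda_j},\qquad \zeta(z)=\sum_{j\ge1}\lambda_j^{-z}.
\]

\subsection{Heat trace results}

\begin{theo}\label{T:heat}
For every $\gamma\in(0,2)$ there is $\delta>0$ such that, as $t\to0$,
\[
\E_\gamma[\Hb(t)]=\frac{c_\gamma}t+a_\gamma\chi+O(t^\delta),\qquad\text{where}\quad a_\gamma=\frac1{6\,(1-\gamma^4/16)} .
\]
\end{theo}

Thus the expected spectrum determines the genus. For the quantum sphere with $\gamma=\sqrt{8/3}$ the constant term is $3/5$, against $1/3$ for every smooth sphere.

The value of $a_\gamma$ has a meaning. According to \cite{KPZ,Dav,DK}, the partition function of surfaces of area $A$ is proportional to $A^{-1-\kappa}$; this is the string susceptibility law. Regarding $\gamma$ as a function of $\cc\in(-\infty,1)$ through \eqref{eq:c}, we have
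\begin{equation}\label{eq:dgamma}
\partial_\cc\gamma=\frac{\gamma}{12\,Q(Q-\gamma)},\qquad -2\,\partial_\cc\kappa=\frac{2\chi}{3\gamma^2Q(Q-\gamma)}=a_\gamma\chi .
\end{equation}
A constant term $a_\gamma\chi$ in the heat trace makes $(\det\Delta)^{-s/2}$, divided by its zero mode factor, scale like $A^{sa_\gamma\chi/2}$. By \eqref{eq:dgamma}, this is precisely the first order change of the KPZ exponent.

\subsection{Determinant results}

The logarithm of the determinant with cutoff $t>0$ is $-W_t$, where
\[
W_t=\int_t^\infty(\Hb(u)-1)\frac{du}u .
\]
An \textbf{observable} is an element of the algebra generated by the $W_t$, $t>0$, and by the functions $f(\bar\mu(u_1),\dots,\bar\mu(u_j))$ with $f,u_1,\dots,u_j$ smooth. Observables determine the law of $\bar\mu$, and we will see that they have all moments under $\P_\gamma$. We write $\det'\Delta_g$ for the usual zeta-regularised determinant of $-\frac12\Delta_g$.

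\begin{theo}\label{T:det}
Let $\gamma\in(0,2)$ and let $F$ be an observable. The function $z\mapsto Z_\gamma[F\zeta(z)]$ is holomorphic for $\Re z>1$. For some $\delta>0$ it extends meromorphically to $\Re z>-\delta$, with no pole other than $z=1$. Define
\[
Z_\gamma[F\log\det]:=-\frac{d}{dz}\Big|_{z=0}Z_\gamma[F\zeta(z)].
\]
Then, for a constant $C_\gamma$ depending only on $\gamma$,
\begin{equation}\label{eq:main}
-\frac12Z_\gamma[F\log\det]=\frac{d}{ds}\Big|_{s=0}\left\{\Big(e^{C_\gamma\chi}\,\frac{\det'\Delta_g}{|M|}\Big)^{-s/2}Z_{\gamma(\cc+s)}[F]\right\}.
\end{equation}
\end{theo}

The expression in braces is the one predicted in \cite{Dav,DK}. It is the LQG partition function at the shifted central charge, multiplied by the partition function of $s$ free bosons, which carries the dependence on the moduli of $g$. The only undetermined term is a multiple of $\chi$.

Now weight $\P_\gamma$ by $e^{sW_t/2}$. The $k$th coefficient in the expansion of the weighted expectation of $F$ in powers of $s$ is, up to $k!$, the joint cumulant of $F$ with $k$ copies of $W_t/2$. We identify all these coefficients in the limit, giving each copy its own cutoff.

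\begin{theo}\label{T:all}
Let $F$ be an observable. Locally uniformly in $\gamma\in(0,2)$,
\begin{equation}\label{eq:cov}
\lim_{t\to0}\cov_\gamma\big(F,\tfrac12W_t\big)=\partial_\cc\,\E_\gamma[F].
\end{equation}
For every $k\ge1$, in the sense of distributions in the variable $\cc\in(-\infty,1)$,
\[
\lim_{t_1\to0}\cdots\lim_{t_k\to0}\ \cum_\gamma\big(F,\tfrac12W_{t_1},\dots,\tfrac12W_{t_k}\big)=\partial_\cc^k\,\E_\gamma[F].
\]
\end{theo}

Theorem \ref{T:all} is a statement about the expansion in $s$. We do not prove the corresponding statement for a fixed $s\neq0$ and a single cutoff, which remains open.

\begin{conjecture}
For $s<0$, the law $\P_\gamma$ weighted by $e^{sW_t/2}$ and normalised converges weakly to $\P_{\gamma(\cc+s)}$ as $t\to0$.
\end{conjecture}

\subsection{Brownian loops and heuristic connection to the Liouville action}

Let $\nu(\ell)$ be the quantum clock of a loop $\ell$. Apart from the zero eigenvalue, $\Gamma(z)\zeta(z)$ is the integral of $(\nu(\ell)/A)^z$ against the Brownian loop measure. At $z=0$ the field disappears from this integrand. So $\zeta'(0)$ can depend on the field only through a factor $z$ cancelling a pole, and the poles come from infinitesimal loops.

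A small loop feels the surrounding field through $|\nabla X|^2$. The coefficient is the expected squared radius of gyration of a Brownian loop under its normalised quantum clock. We show that this equals $1/(3\gamma Q)$ (Proposition \ref{P:gyr}). Formally this gives
\[
-\log\det\approx\frac1{12\pi Q^2}\int|\nabla X|^2,
\]
which is the Liouville action of the conformal factor $X/Q$, as in \cite{APPS}. Weighting by the power $-s/2$ then changes the stiffness of $X/Q$ from $Q^2$ to $Q^2-s/6$.

This accounts for the change in the law of the field, but not for the change of $\gamma$ in the exponential. When we test against a function of $\mu$, a second pole appears at $z=0$. It is created by the quantum area lying at the same scale as the loop. The two residues are $\chi/(3\gamma Q)$ and $\chi/(6Q(Q-\gamma))$, and their sum is $a_\gamma\chi$. The finite parts add up to the derivative in $\cc$.

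Several tools are borrowed. The link between loops and determinants is in \cite{LJ,APPS}, and its LQG version rests on the bridge decomposition of \cite{RV}. We use the Ornstein--Uhlenbeck description of the lateral field as in \cite{GKRV}. The continuation in $z$ proceeds annulus by annulus, in the spirit of the analyticity argument of \cite{KRV}.

\subsection{Organization of the paper}

\begin{itemize}
\item Section \ref{SS:prelim} collects moment bounds and the loop representation.
\item Section \ref{S:small} continues the contribution of small loops meromorphically.
\item Section \ref{S:anomaly} computes its Laurent expansion at $z=0$.
\item Section \ref{S:end} treats the remaining loops and proves the three theorems.
\item The appendices contain the proofs of two technical lemmas.
\end{itemize}

\subsection{Preliminaries and notations}\label{SS:prelim}

Throughout, an observable $F$ is fixed, and all estimates are locally uniform in $\gamma$. We set
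\[
n=\frac4{\gamma^2},\qquad \xi(z)=\gamma Qz-\frac{\gamma^2z^2}2,\qquad \eta(z)=\xi(1+z)-2=\gamma(Q-\gamma)z-\frac{\gamma^2z^2}2 .
\]
The zeros of $\xi$ are $0$ and $n+1$, and those of $\xi-2$ are $1$ and $n$. We write $\Lg(y,y')=2+|\log d(y,y')|$. The symbol $C_*$ denotes a real constant which depends only on $\gamma$ and may change from line to line.

\paragraph{Moments of the area.} Let $\alpha\in[\gamma,Q)$. An \emph{$\alpha$-shift} is a deterministic function lying between $-C$ and $C+\alpha\sum_i\log^+(1/d(\cdot,y_i))$, for at most three points $y_i$ at mutual distance at least $1/C$. We use two standard facts (\cite[Lemma 3.10]{DKRV}, \cite[Chapter 3]{BP}).
\begin{itemize}
\item[(G1)] After an $\alpha$-shift of $X$, the area $A$ has moments of all orders $p<\frac2\gamma(Q-\alpha)$, and the area of a fixed open set has all negative moments. The bounds depend on the shift only through $\alpha$ and $C$. For $\alpha=\gamma$ the threshold is $n-1$.
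\item[(G2)] Without a shift, $\E[\sup_y\mu(B(y,r))^p]\le Cr^{\xi(p)-2}$ for $1<p<n$.
\end{itemize}
For $\tau>0$, a finite measure $\rho$ and a nonempty open set $O$, put
\[
[\rho]_\tau=1+\sup_{y,\,r\le1}\frac{\rho(B(y,r))}{r^\tau\rho(M)},\qquad
\Lambda_\tau=1+\sup_{y,\,r\le1}r^{-\tau}\min\Big(1,\frac{\mu(B(y,r))}{\mu(O)}\Big).
\]
Then $[\rho]_\tau\le\Lambda_\tau$ whenever $\mu|_O\le\rho\le\mu$. We claim that, with or without an $\alpha$-shift,
\begin{equation}\label{eq:Lambda}
\text{for every }p<\infty,\quad \Lambda_\tau\in L^p\text{ if }\tau\text{ is small enough.}
\end{equation}
Indeed, by (G2) the variable $\Xi=\sup_{y,r\le1}r^{-c}\mu(B(y,r))$ has a positive moment for some $c>0$. The same holds after a shift $j$, because $\int_Be^{\gamma j}d\mu\le(\int e^{\gamma sj}d\mu)^{1/s}\mu(B)^{1-1/s}$ and we may choose $s>1$ with $s\alpha<Q$. Finally $\Lambda_\tau\le1+(\Xi/\mu(O))^{\tau/c}$ for $\tau\le c$.

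\paragraph{Observables.} We extend $F$ and $\theta$ to finite measures by homogeneity of degree zero. Primes denote derivatives along segments of measures: for example, $\frac d{ds}F(\rho+s(\tilde\rho-\rho))|_{s=0}=\int F'(\rho;y)(\tilde\rho-\rho)(dy)$.

\begin{lem}\label{L:obs}
The observable $F$ is twice differentiable on measures with $[\rho]_\tau<\infty$. There is $m_F<\infty$ such that, for all small $\tau$ and all probability measures $\rho$,
\[
|F(\rho)|+\|F'(\rho;\cdot)\|_{C^{\tau/4}}+\sup_{y\ne y'}\frac{|F''(\rho;y,y')|}{\Lg(y,y')^2}\le C_\tau[\rho]_\tau^{m_F}.
\]
On sets where $[\rho]_\tau$ is bounded, $F,F',F''$ are jointly continuous in $\rho$ (for weak convergence) and in $y\neq y'$.
\end{lem}

The proof is in Appendix \ref{A:obs}. Define
\[
\Phi_z(\rho)=\rho(M)^{\kappa-z}\theta(\rho)F(\rho),\qquad\Phi=\Phi_0 .
\]
When no argument is shown, the argument is $\mu$. There is $\eps_0>0$ such that
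\begin{equation}\label{eq:int}
A^{\kappa+s}\theta\in L^{1+\eps_0}\qquad\text{for all }s\le\eps_0 .
\end{equation}
This is clear if $\chi\le0$. On the sphere $\kappa=n+1$. With $\Pi=\prod_i\mu(\vartheta_i)\le CA^3$ we get
\[
\E[(A^{\kappa+s}\theta)^{1+\eps_0}]\le C\,\E[\Pi A^{3\eps_0+(n-2+s)(1+\eps_0)}].
\]
Weighting by $\Pi$ produces a mixture of $\gamma$-shifts, and the exponent of $A$ is below $n-1$, so (G1) applies.

Each derivative at a point $y$ costs a factor $1/A+\sum_i\vartheta_i(y)/\mu(\vartheta_i)$ (the sum is absent if $\chi\le0$). The product of this factor with $\mu$ gives mass at most $C\Lambda_\tau r^\tau$ to balls of radius $r$, for suitable sets $O$. Hence \eqref{eq:Lambda}, \eqref{eq:int} and Lemma \ref{L:obs} give
\begin{equation}\label{eq:int2}
|\Phi|+\int|\Phi'|\,d\mu+\iint\Lg\,|\Phi''|\,d\mu\,d\mu\in L^{1+\eps_0/2}.
\end{equation}
We may therefore define
\[
I=\E[\Phi],\qquad J=\E[\Phi\log A],\qquad \cD=\E\Big[\int m\,\Phi'\,d\mu+\iint G\,\Phi''\,d\mu\,d\mu\Big].
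\]
By homogeneity, $\int\Phi'd\mu=\kappa\Phi$.

For a fixed functional $\Phi$ we have $\partial_\gamma\E[\Phi(\mu)]=\gamma\cD$. This is Kahane's interpolation formula \cite{Kah}. For a mollified field it follows from Gaussian integration by parts. Its integrated form passes to the limit by the continuity in Lemma \ref{L:obs}, since \eqref{eq:int2} holds uniformly in the mollification. Including the dependence of $\kappa$ and of the prefactor on $\gamma$, and using \eqref{eq:dgamma}, we see that $Z_\gamma[F]$ is $C^1$ in $\cc$ and
\begin{equation}\label{eq:dZ}
2\gamma\,\partial_\cc Z_\gamma[F]=\frac{\gamma^2\cD-I}{6Q(Q-\gamma)}-a_\gamma\chi J .
\end{equation}

\paragraph{Brownian loops.} Let $p_T$ be the heat kernel of $\frac12\Delta_g$ and $P^T_{x\to y}$ the law of the bridge. Write $T_g(\ell)$ for the duration of a loop, and
\[
\cL_x=\int_0^\infty p_T(x,x)P^T_{x\to x}\,dT,\qquad \cL(d\ell)=\int_M\frac{\cL_x(d\ell)}{T_g(\ell)}\,v(dx).
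\]
Up to time parametrisation, $\cL_x$ and the unrooted version of $\cL$ are conformally invariant \cite{LW}. The quantum clock $\nu$ is the additive functional with Revuz measure $\mu$. It is the multiplicative chaos of $X$ along the path \cite{GRV,Ber15}, and $\nu(\ell)$ denotes its total mass.

By the bridge decomposition \cite{RV}, the resolvent kernel of Liouville Brownian motion is $\int_0^\infty p_T(x,y)E^T_{x\to y}[e^{-w\nu/A}]dT$. Mark two points of a loop according to $\nu$ and cut the loop there. This gives $\cL[(\nu/A)^2e^{-w\nu/A}]=\sum_{j\ge0}(\lambda_j+w)^{-2}$ for $w>0$. The sum is finite, because
\begin{equation}\label{eq:HS}
\zeta(2)\le\pi^{-2}\iint G^2\,d\bar\mu\,d\bar\mu\le C\Lambda_\tau .
\end{equation}
Inverting the Laplace transform, we find that almost surely
\begin{equation}\label{eq:loop}
\text{the image of $\cL$ under $\ell\mapsto\nu(\ell)/A$ is }\Hb(t)\,\frac{dt}t .
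\end{equation}

\paragraph{Charts.} Replacing $g$ by $\lambda^2g$ does not change $\P_\gamma$. It multiplies $Z_\gamma$ by $\lambda^{Q^2\chi}$ and $\det'\Delta_g/|M|$ by $\lambda^{-\chi/3}$. As $\partial_\cc Q^2=-1/6$, the validity of \eqref{eq:main} is unaffected. We therefore enlarge $g$ as much as we need. Then each $x\in M$ is the origin of a conformal chart $y\in2\D$ in which
\[
g=e^{2\sigma}|dy|^2,\qquad\sigma(y)=-\log(1+K|y|^2/4).
\]
On the sphere we also require each chart to meet the support of at most one $\vartheta_i$. In a chart, $\mu$ and $\nu$ are the Euclidean area and clock of the field $X+Q\sigma$.

A loop rooted at $x$ is \textbf{small} if it stays in $\frac12\D$ in the chart at $x$, and \textbf{big} otherwise. Let $\beta$ be a planar Brownian bridge from $0$ to $0$ of unit duration, rescaled so that $\max|\beta|=1/2$, and let $T$ be its new duration. All positive and negative moments of $T$ are finite. By conformal invariance and scaling, the restriction of $\cL_x$ to small loops is $\frac1\pi\int_0^\infty\mathrm{Law}(e^{-u}\beta)\,du$. Expanding $\sigma$ gives
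\begin{equation}\label{eq:w}
\frac1{\pi T_g(e^{-u}\beta)}=e^{2u}w_0+Kw_1+\tilde w_u,\qquad w_0=\frac1{\pi T},\quad w_1=\frac{\int_0^T|\beta_s|^2ds}{2\pi T^2},\quad|\tilde w_u|\le\frac{Ce^{-2u}}T .
\end{equation}
We write $\sE$ for expectation over $\beta$ and, when present, an independent whole plane GFF $h$ with zero average on the unit circle. We write $\|\cdot\|_p$ for the corresponding norm. Since $w_1$ is scale invariant, it can be computed on the unit bridge, and $\sE[w_1]=1/(6\pi)$.

\begin{lem}\label{L:clock}
We have $\sE[\nu_h(\beta)^q]<\infty$ for all real $q<n$. For $q>0$, uniformly in $x\in M$ and $T'>0$,
\[
\E\otimes E^{T'}_{x\to x}\big[\nu^{-q};\ \ell\text{ is big}\big]\le C_q(1+T')^{-q}.
\]
\end{lem}

The proof is in Appendix \ref{A:clock}.

\section{Meromorphic continuation for small loops}\label{S:small}

The object of this section and the next is
\[
S(z)=\int_{\rm small}\E\big[\Phi_z\,\nu(\ell)^z\big]\,\cL(d\ell)=\int_MS_x(z)\,v(dx),
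\]
where $S_x$ is the contribution of the loops rooted at $x$. Let $\Sigma=\{-2\delta<\Re z<1+2\delta\}$, and put
\[
\mathsf r=-\tfrac12\sE[w_0]+\int_0^\infty\sE[\tilde w_u]\,du .
\]

\begin{prop}\label{P:small}
If $\delta$ is small enough, the integral $S(z)$ converges absolutely for $1<\Re z\le1+2\delta$ and extends meromorphically to $\Sigma$. The extension is $O(|z|^2)$ as $|\Im z|\to\infty$. Its only possible poles are simple poles at $0$ and $1$. The residue at $1$ is $c_\gamma I$, and as $z\to0$,
\begin{equation}\label{eq:laurent}
S(z)=\frac{a_\gamma\chi I}z+2\gamma\,\partial_\cc Z_\gamma[F]+\big(|M|\mathsf r+C_*\chi\big)I+O(z).
\end{equation}
\end{prop}

We prove everything except \eqref{eq:laurent} here. The plan is to reveal the field around $x$ one scale at a time. The conditional expectation of the loops below a given scale can be continued explicitly. Its increments are centred, so they are correlated with $\Phi_z$ only through the area of a small disc. In this section $x$ is fixed, and all estimates are uniform in $x$.

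\subsection{Radial decomposition}

Let $b$ be the average of $X+Q\sigma$ over the unit circle of the chart. Define a finite measure $\Pb=e^{Q\chi b}\,\P$. If a functional satisfies $\Psi(X+a)=e^{Q\chi a}\Psi(X)$ for constants $a$, then
\begin{equation}\label{eq:hom}
\E[\Psi(X)]=\Eb[\Psi(X-b)].
\end{equation}
This applies to $\Phi_z\nu(\ell)^z$. Under $\Pb$, the symbols $\mu,\nu,A$ always refer to the field $X-b$. In the chart we put $h^0=X+Q\sigma-b$.

Let $\D_u=e^{-u}\D$, and let $\cG_u$ be generated by $X-b$ outside $\D_u$. Let $B_u$ be the average of $h^0$ on $\partial\D_u$, and set
\[
h^u=h^0(e^{-u}\cdot)-B_u\ \text{ on }\D,\qquad\varphi_u=h^u|_{\partial\D},\qquad e_u=e^{\gamma(B_u-Qu)} .
\]
The weight $e^{Q\chi b}$ shifts $X$ by a function whose Laplacian in $\D$ is $2\pi Q\chi/|M|=QK$. Since $\Delta_g\sigma=-K$, the mean of $h^0$ is harmonic in $\D$. So under $\Pb$, given $\cG_u$, the field $h^u$ is a Dirichlet GFF plus the harmonic extension of $\varphi_u$.

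Consequently $B$ is a standard Brownian motion, independent of $\cG_0$ and of $\varphi$. In the expansion
\[
\varphi_u(e^{i\phi})=\sum_{j\ge1}j^{-1/2}N^{(j)}_u\cdot(\cos j\phi,\sin j\phi),
\]
the $N^{(j)}$ evolve as independent planar Ornstein--Uhlenbeck processes of rate $j$ with standard Gaussian stationary law. We write $N=N^{(1)}$. Let $P_u$ be the semigroup of $\varphi$ and $\varpi$ its stationary law. If $\varphi_0$ had law $\varpi$, then $h^0$ would have the law of $h|_\D$.

The change of coordinates formula gives $\mu(\D_u)=e_u\mu_{h^u}(\D)$ and $\nu(e^{-u}\beta)=e_u\nu_{h^u}(\beta)$. For a functional $Y$ of the field in $\D$, let $\bar Y(\varphi)$ be its conditional expectation given the boundary values. Then for complex $z$,
\begin{equation}\label{eq:markov}
\Eb\big[e_{k+u}^z\,Y(h^{k+u})\,\big|\,\cG_k\big]=e_k^z\,e^{-\xi(z)u}\,P_u\bar Y(\varphi_k).
\end{equation}

The generator of $P_u$ has spectrum $\{0,-1,-2,\dots\}$, with Hermite polynomials as eigenfunctions. No eigenfunction at level one is rotation invariant. At level two the only invariant one is $|N|^2-2$, which has variance $4$. By hypercontractivity \cite[Chapter 5]{Jan}, we deduce for $1<r<\infty$ that
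\begin{equation}\label{eq:mix}
\|P_uf-\varpi(f)\|_r\le Ce^{-u}\|f\|_r,
\end{equation}
and, if $f$ is rotation invariant,
\begin{equation}\label{eq:mix2}
\big\|P_uf-\varpi(f)-\tfrac14e^{-2u}\varpi\big(f\cdot(|N|^2-2)\big)(|N|^2-2)\big\|_r\le Ce^{-3u}\|f\|_r .
\end{equation}

Let $\mu_k$ be the restriction of $\mu$ to $M\setminus\D_k$, and $A_k$ its mass. These are $\cG_k$-measurable. If $\chi\le0$, put $\Theta=1$ and $d_0=\kappa-1$. On the sphere, let $\Theta$ be the product of two factors $\mu(\vartheta_i)$ whose supports avoid the chart, and put $d_0=\kappa-3$. In both cases $d_0\le n-2$ and $\Theta$ is $\cG_0$-measurable. As a function of the remaining factors, $\Phi_z/\Theta$ is homogeneous of degree $d_0+1-z$. With $O=M\setminus\overline\D$ in the definition of $\Lambda_\tau$, set
\[
\cW=\Theta\,\Lambda_\tau^{m_F+1}\max\{\,\mathsf a^{\mathsf d}:\ A_0\le\mathsf a\le A,\ |\mathsf d-d_0|\le2\eps\,\}.
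\]

Parameters are chosen in the following order. First fix $\max(1,n-1)<p_1<p<n$. Next take $\eps$ small, in particular so that $p(1+2\eps)<n$. Then take $\tau$ small, and finally $\delta$ much smaller still. Below, $c>0$ denotes small constants.

\begin{lem}\label{L:basic}
For $|s-1|\le2\eps$, $k\ge0$ and every functional $Y$,
\[
\Eb\big[\cW\,e_k^s\,|Y(h^k)|\big]\le Ce^{-\xi(s)k}\|Y\|_p .
\]
\end{lem}

\begin{proof}
The measure $\tilde\Pb=e^{\xi(s)k}\,\Theta\,e_k^s\,\Pb$ has bounded mass. By Girsanov's theorem it is a mixture of $\gamma(1+2\eps)$-shifts, uniformly in $k$. Let $p_1'$ be conjugate to $p_1$. Our choice of $p_1$ gives $(n-2)p_1'<n-1$. So (G1) and \eqref{eq:Lambda} show that $\cW/\Theta$ is bounded in $L^{p_1'}(\tilde\Pb)$, for $\eps$ and $\tau$ small. (The normalisation by $b$ contributes a lognormal factor.)

It remains to bound $Y(h^k)$ in $L^{p_1}(\tilde\Pb)$. The weight $e_k^s$ does not affect $h^k$. In each component of the mixture, $\varphi_0$ is Gaussian with a mean of bounded Cameron--Martin norm. Its covariance differs from that of $\varpi$ by a smooth kernel, which tends to zero as $g$ is enlarged. So for any prescribed $r$ we may assume that its law has a density bounded in $L^r(\varpi)$. The same then holds for $\varphi_k$, as $P_k$ is a contraction. We conclude with H\"older's inequality.
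\end{proof}

The last argument also shows that functions of $h^k$ with all moments under $\sE$ have all moments under $\Pb$.

\begin{lem}\label{L:incr}
Let $z\in\overline\Sigma$, $a=\Re z$ and $C_z=C(1+|z|)^2$.
\begin{itemize}
\item[(i)] If $0\le q\le1$ and $|a+q-1|\le2\eps$, then $|\Phi_z-\Phi_z(\mu_k)|\le C_z\cW\mu(\D_k)^q$. If $|a-1|\le2\eps$, then $|\Phi_z|\le C_z\cW$.
\item[(ii)] Let $|a|\le2\delta$ and $\Psi_k=\Phi_z'(\mu_k;x)$. Then $|\Psi_k|\le C_z\cW$ and $|\Psi_{k+1}-\Psi_k|\le C_z\cW\mu(\D_k)^\eps$. Moreover
\[
|\Phi_z-\Phi_z(\mu_k)-\Psi_k\mu(\D_k)|\le C_z\cW\mu(\D_k)\big(\mu(\D_k)^\eps+e^{-k\tau/4}\big).
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $\mu_0\le\rho\le\mu$. The derivative of order $j\le2$ of $\Phi_z$ at $\rho$, evaluated at points of $\D$, satisfies the bound of Lemma \ref{L:obs} multiplied by $C_z\Theta\rho(M)^{d_0+1-a-j}$.

Suppose that $\mu(\D_k)\le A_k$. Then all measures between $\mu_k$ and $\mu$ have mass comparable to $A$, and we integrate these bounds along segments. For the second derivative, the Cauchy--Schwarz inequality gives
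\[
\int_{\D_k}\Lg(y,\cdot)^2d\mu\le C\Lambda_\tau A\,(\mu(\D_k)/A)^{1/2}.
\]
The term $e^{-k\tau/4}$ comes from the H\"older continuity of $\Phi_z'(\mu_k;\cdot)$.

Suppose that $\mu(\D_k)>A_k$. Then we bound each term separately, and use $\rho(M)\le2\mu(\D_k)$ to extract the required power of $\mu(\D_k)$.
\end{proof}

\subsection{Conditional expectation of the small loops}

Let $\sE_\beta$ denote the average over $\beta$ alone. Define
\[
L_k=\int_k^{k+1}\sE_\beta\Big[\frac{\nu(e^{-u}\beta)^z}{\pi T_g(e^{-u}\beta)}\Big]du,\qquad R_k=\Eb\Big[\sum_{j\ge k}L_j\,\Big|\,\cG_k\Big],\qquad\Delta_k=L_k+R_{k+1}-R_k .
\]
For $1<a=\Re z\le1+2\delta$, Lemmas \ref{L:clock}, \ref{L:basic} and \ref{L:incr} give $\Eb|\Phi_zL_k|\le C_ze^{(2-\xi(a))k}$, which is summable. So $S_x(z)=\sum_k\Eb[\Phi_zL_k]$ converges absolutely.

Put $\Upsilon^i_z(\varphi)=\sE[w_i\,\nu_h(\beta)^z\mid\varphi]$ for $i=0,1$, where $\varphi=h|_{\partial\D}$. Define $\tilde\Upsilon^u_z$ in the same way from $\tilde w_u$. Set
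\[
\mathsf m_i(z)=\varpi(\Upsilon^i_z),\qquad\mathsf s(z)=\tfrac14\varpi\big(\Upsilon^0_z\cdot(|N|^2-2)\big).
\]

\begin{lem}\label{L:R}
The variable $R_k$ continues meromorphically to $\Sigma$ as
\begin{equation}\label{eq:R}
R_k=e_k^z\Big[e^{2k}\Big(\frac{\mathsf m_0(z)}{\xi(z)-2}+\frac{\mathsf s(z)}{\xi(z)}(|N_k|^2-2)+\cR_z(\varphi_k)\Big)+\frac{K\mathsf m_1(z)}{\xi(z)}+\cR^k_z(\varphi_k)\Big].
\end{equation}
Here $\cR_z$ and $\cR_z^k$ are holomorphic, and bounded in every $L^r(\varpi)$ uniformly in $z$ and $k$. We have $\mathsf s(0)=0$, $\cR_0=0$ and $\cR^k_0=\int_k^\infty\sE[\tilde w_u]du$. Moreover $\Eb[\Delta_k|\cG_k]=0$ and
\begin{equation}\label{eq:Delta}
\Delta_k=e_k^z\big(e^{2k}\,V_z(h^k)+V_z^k(h^k)\big),
\end{equation}
where the functional $V_z$ depends only on $\gamma$ and $z$. The only pole of $V_z$ and $V^k_z$ is a simple one at $z=1$. They are $O(1+|z-1|^{-1})$ in $\|\cdot\|_r$, uniformly on any range of $z$ where $r\Re z$ stays bounded away from $n$ from below.
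\end{lem}

\begin{proof}
By \eqref{eq:w} and \eqref{eq:markov}, for $\Re z>1$,
\[
R_k=e_k^z\int_0^\infty e^{-\xi(z)u}\,P_u\big[e^{2(k+u)}\Upsilon^0_z+K\Upsilon^1_z+\tilde\Upsilon^{k+u}_z\big](\varphi_k)\,du .
\]
The loop $\beta$ stays in $\frac12\overline\D$, where the supremum of the harmonic extension of $\varphi$ has Gaussian tails. With Lemma \ref{L:clock}, this shows that $\Upsilon^i_z$ and $e^{2u}\tilde\Upsilon^u_z$ are holomorphic and bounded in every $L^r(\varpi)$ on $\Sigma$. They are also rotation invariant.

Apply \eqref{eq:mix2} to $\Upsilon_z^0$ and \eqref{eq:mix} to $\Upsilon^1_z$. The explicit terms integrate to those shown in \eqref{eq:R}. The remainders converge on all of $\Sigma$, because $\Re\xi(z)\ge\xi(\Re z)>-1/2$. At $z=0$ every $\Upsilon$ is constant, which gives the stated values.

Formula \eqref{eq:Delta} follows from \eqref{eq:w} and \eqref{eq:R}; $V_z$ collects the terms containing $w_0$. The pole at $0$ cancels in $R_{k+1}-R_k$. The restriction on $r$ comes from $L_k$, through Lemma \ref{L:clock}. The conditional expectation vanishes for $\Re z>1$ by definition, and elsewhere by analyticity.
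\end{proof}

\subsection{Summation over scales}

Define
\[
D_k(z)=\Eb\big[(\Phi_z-\Phi_z(\mu_k))\Delta_k\big].
\]
When $\Re z$ is near $1$ or near $0$, the product $\Phi_z(\mu_k)\Delta_k$ is integrable. Near $1$ this follows from Lemma \ref{L:basic}. Near $0$, $\Delta_k$ has high moments and the proof of \eqref{eq:int} applies to $\Phi_z(\mu_k)$. In these cases $D_k=\Eb[\Phi_z\Delta_k]$, so that
\begin{equation}\label{eq:partial}
S^k_x(z):=\Eb[\Phi_zR_0]+\sum_{j<k}D_j(z)=\Eb\Big[\Phi_z\Big(R_k+\sum_{j<k}L_j\Big)\Big].
\end{equation}
For $\Re z>1$ we have $\Eb[\Phi_zR_k]\to0$ by Lemma \ref{L:basic}. Hence
\begin{equation}\label{eq:series}
S_x(z)=\Eb[\Phi_zR_0]+\sum_{k\ge0}D_k(z).
\end{equation}
The first term is meromorphic on $\Sigma$ by \eqref{eq:int} and Lemma \ref{L:R}. The next lemma handles the series. Let $Y_z=\mu_h(\D)V_z(h)$ and $\omega(z)=\sE[Y_z]$.

\begin{lem}\label{L:sum}
There is $\delta_1>0$ such that the following holds for $\delta$ small.
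\begin{itemize}
\item[(i)] If $z\in\Sigma$ and either $\Re z\ge\delta$ or $|\Im z|\ge\delta_1$, then $|D_k(z)|\le C_z(1+|z-1|^{-1})e^{-ck}$.
\item[(ii)] On the rectangle $|\Re z|<2\delta$, $|\Im z|<2\delta_1$, the limit
\[
U_x(z)=\lim_{j\to\infty}U^j(z),\qquad U^j(z)=e^{\xi(1+z)j}\,\Eb[\Psi_je_j^{1+z}],
\]
exists uniformly, and $D_k(z)=e^{-\eta(z)k}\omega(z)U_x(z)+O(e^{-ck})$.
\end{itemize}
\end{lem}

\begin{proof}
Write $a=\Re z$. If $a\ge\delta$, apply Lemma \ref{L:incr}(i) with $q=\min(1,1+3\delta-a)$. Then $s=a+q$ lies in $[1+\delta,1+3\delta]$. As $ps<n$, the functionals $\mu_h(\D)^q|V_z|$ and $\mu_h(\D)^q|V^k_z|$ are in $L^p$. Lemma \ref{L:basic} gives $|D_k|\le C_z(1+|z-1|^{-1})e^{(2-\xi(s))k}$, and $\xi(s)>2$.

From now on $|a|<2\delta$, so that $\xi(1+a)=2+O(\delta)$ and $\xi(1+a+\eps)\ge2+c\eps$.

\emph{Step 1: linearisation.} By Lemmas \ref{L:incr}(ii) and \ref{L:basic}, and \eqref{eq:Delta},
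\[
D_k=e^{2k}\,\Eb\big[\Psi_k\,e_k^{1+z}\,Y_z(h^k)\big]+O(C_ze^{-ck}).
\]
Indeed the three error terms have orders $e^{-\xi(1+a)k}$, $e^{(2-\xi(1+a+\eps))k}$ and $e^{(2-\xi(1+a)-\tau/4)k}$.

\emph{Step 2: separation of scales.} Let $j=\lfloor k/2\rfloor$ and $j\le i<k$. Condition on $\cG_{i+1}$ using \eqref{eq:markov}. Then apply Lemma \ref{L:incr}(ii), and Lemma \ref{L:basic} at scale $i$ with $s=1+a+\eps$. This gives
\[
\big|\Eb[(\Psi_{i+1}-\Psi_i)e_k^{1+z}Y_z(h^k)]\big|\le C_z\,e^{-\xi(1+a+\eps)i}\,e^{-\xi(1+a)(k-i)} .
\]
The sum over $i$ is $O(C_ze^{-2k-ck})$, so we may replace $\Psi_k$ by $\Psi_j$.

\emph{Step 3: mixing.} Condition on $\cG_j$. By \eqref{eq:mix} and Lemma \ref{L:basic}, we may replace $P_{k-j}\bar Y_z(\varphi_j)$ by $\omega(z)$, with an error in $D_k$ of order $C_ze^{O(\delta)k-(k-j)}$. We obtain
\begin{equation}\label{eq:Dk}
D_k=e^{-\eta(z)k}\,\omega(z)\,U^j(z)+O(C_ze^{-ck}).
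\end{equation}

\emph{Step 4: conclusion.} We have $\Re\xi(1+z)=\xi(1+a)+\gamma^2(\Im z)^2/2$. Also $e^{\xi(1+z)i}e_i^{1+z}$ is a martingale. As in Step 2, it follows that
\[
|U^{i+1}-U^i|\le C_z\exp\big\{\big(\gamma^2(\Im z)^2/2-c\eps\big)i\big\}.
\]
Choose $\delta_1$ so that this decays exponentially for $|\Im z|\le2\delta_1$. Since $|e^{-\eta(z)k}|\le e^{O(\delta)k}$, part (ii) follows from \eqref{eq:Dk}.

For $|\Im z|\ge\delta_1$, Lemma \ref{L:basic} gives
\[
|e^{-\eta(z)k}U^j|\le C_z\exp\big\{O(\delta)k-\gamma^2\delta_1^2(k-j)/2\big\}.
\]
This decays exponentially if $\delta\ll\delta_1^2$, which completes the proof of (i).
\end{proof}

We can take the rectangle so small that $1-e^{-\eta(z)}$ vanishes there only at $z=0$. Then \eqref{eq:series} and Lemma \ref{L:sum} give the meromorphic continuation of $S_x$, the location of its poles and the bound $O(|z|^2)$. They also give, on the rectangle,
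\begin{equation}\label{eq:tail}
S_x(z)=S_x^k(z)+\frac{e^{-\eta(z)k}}{1-e^{-\eta(z)}}\,\omega(z)U_x(z)+O(e^{-ck}),
\end{equation}
with a holomorphic error term.

It remains to find the residue at $1$. We have $\sE[\nu_h(\beta)\mid\beta]=T$, so $\mathsf m_0(1)=1/\pi$. The residue of $R_k$ is therefore $e^{2k}e_k/(\pi\xi'(1))=c_\gamma e^{2k}e_k$. By \eqref{eq:partial}, the residue of $S_x$ is $c_\gamma\lim_k\Eb[\Phi_1e^{2k}e_k]$. We return to $\P$ using \eqref{eq:hom}. The average of $X$ on $\partial\D_k$ has variance $k+m(x)+o(1)$. Girsanov's theorem then identifies the limit as
\[
e^{\gamma^2m(x)/2}\,\E\big[\Phi_1(e^{\gamma^2G(x,\cdot)}\mu)\big];
\]
the required uniform integrability was shown in the proof of Lemma \ref{L:basic}. The integral of this expression over $x$ is $\E[A\Phi_1]=I$. So the residue of $S$ is $c_\gamma I$.

\section{Computation of the anomaly}\label{S:anomaly}

We now prove \eqref{eq:laurent}. The coefficient $\mathsf s'(0)$ of the Dirichlet energy in \eqref{eq:R} is the one input that is not explicit, and we compute it first.

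\subsection{The radius of gyration of a Liouville loop}

\begin{prop}\label{P:gyr}
Let $\ell$ be a planar Brownian bridge from $0$ to $0$ of unit duration. Let $\bar\nu$ be its quantum clock in an independent whole plane GFF, normalised to be a probability measure on $[0,1]$. Then
\[
\mathcal V:=\sE\Big[\frac12\iint|\ell_s-\ell_{s'}|^2\,\bar\nu(ds)\bar\nu(ds')\Big]=\frac1{3\gamma Q}.
\]
Consequently $\mathsf s'(0)/(\gamma Q)=1/(12\pi Q^2)$.
\end{prop}

\begin{proof}
We use mass transport on the round sphere with $K=1$, in a stereographic chart covering the whole plane. Take $\psi\in C_c^\infty(0,\infty)$ with $\int\psi(T)dT/T=1$. Take a continuous function $\psi_1$ which equals $1$ near $0$ and vanishes on $[1,\infty)$. For small $t$, let $f=\psi(T_g/t)\,\psi_1(\operatorname{diam}_g)$, a function of unrooted loops.

Under $f\cdot\cL$, mark a point of the loop according to the normalised quantum clock of the spherical GFF. By rotation invariance, the intensity of the marked point is $(\cL[f]/|M|)\,v$. Since $p_T(x,x)=\frac1{2\pi T}+\frac1{12\pi}+O(T)$,
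\begin{equation}\label{eq:mt1}
\frac{\cL[f]}{|M|}=\int\psi(T/t)\frac{dT}{2\pi T^2}+\frac1{12\pi}+o(1)\qquad(t\to0).
\end{equation}

We compute the same intensity in the chart. There $\cL$ is the image of $dy\,\frac{dT}{2\pi T^2}\,\mathrm{Law}(\ell)$ under $y+\sqrt T\ell$. Modulo constants, the spherical GFF is the whole plane GFF, which is translation and scale invariant. So the spherical clock is proportional to $e^{\gamma Q\sigma}\bar\nu$, and the law of $(\ell,\bar\nu)$ does not depend on $(y,T)$.

Let $\ell^*=\ell-\ell_U$, where $U$ is sampled from $\bar\nu$. After a translation of $y$, we find that the intensity has the Lebesgue density
\[
y\mapsto\int_0^\infty\frac{dT}{2\pi T^2}\,\sE\bigg[f(y+\sqrt T\ell^*)\,\frac{e^{\gamma Q\sigma(y)}}{\int e^{\gamma Q\sigma(y+\sqrt T\ell^*_s)}\bar\nu(ds)}\bigg].
\]
This function is continuous, so at $y=0$ it equals \eqref{eq:mt1}. At $y=0$ we have $T\asymp t$ on the support of $f$. Up to relative errors $O(T^2\max|\ell|^4)$,
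\[
T_g=T\Big(1-\frac T2\int_0^1|\ell_s^*|^2ds\Big),\qquad\int e^{\gamma Q\sigma(\sqrt T\ell^*)}d\bar\nu=1-\frac{\gamma QT}4\int|\ell^*|^2d\bar\nu .
\]
The correction to $T_g$ contributes a multiple of $\int\psi'=0$. The cutoff $\psi_1$ contributes $o(1)$. Since $\sE\int|\ell^*|^2d\bar\nu=2\mathcal V$, the density at $0$ is
\[
\int\psi(T/t)\frac{dT}{2\pi T^2}+\frac{\gamma Q\mathcal V}{4\pi}+o(1).
\]
Comparison with \eqref{eq:mt1} gives $\mathcal V=1/(3\gamma Q)$.

For the last claim, write $h$ as $N\cdot y$ plus an independent field. The Laplacian of $\log\nu_h(\beta)$ with respect to $N$ is $\gamma^2$ times the variance of the position of $\beta$ under its normalised clock. Gaussian integration by parts and scaling then give
\[
\mathsf s'(0)=\tfrac14\sE\big[w_0(|N|^2-2)\log\nu_h(\beta)\big]=\frac{\gamma^2\mathcal V}{4\pi}=\frac{\gamma}{12\pi Q}.\qedhere
\]
\end{proof}

\subsection{The Laurent expansion at the origin}

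We integrate \eqref{eq:tail} over $x$, expand both terms at $z=0$ for fixed $k$, and then let $k\to\infty$. The error term is holomorphic and uniformly small, so the Laurent coefficients converge.

\paragraph{The first term.} We use Lemma \ref{L:R}, Proposition \ref{P:gyr}, $\mathsf m_1(0)=1/(6\pi)$ and $\log e_k=\gamma B_k-\gamma Qk$. They give
\begin{equation}\label{eq:R0}
R_k+\sum_{j<k}L_j=\frac K{6\pi\gamma Q}\Big(\frac1z+\gamma B_k\Big)+\mathsf r+C_*K+\frac{e^{2k}(|N_k|^2-2)}{12\pi Q^2}+O(z).
\end{equation}
Here the term $-Kk/(6\pi)$ coming from $e_k^z$ has cancelled the term $Kk/(6\pi)$ in $\sum_{j<k}L_j$.

Multiply by $\Phi_z=\Phi\,(1-z\log A+O(z^2))$ and return to $\P$ using \eqref{eq:hom}. Then $B_k$ becomes a circle average of $X$ around $x$, plus $o(1)$. The integral of this circle average over $x$ is zero, because $X$ has zero mean and the curvature is constant. Since $K|M|=2\pi\chi$,
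\begin{equation}\label{eq:first}
\int S^k_x(z)\,v(dx)=\frac\chi{3\gamma Q}\Big(\frac Iz-J\Big)+(|M|\mathsf r+C_*\chi)I+\frac{\mathcal E_k}{12\pi Q^2}+o(1)+O(z),
\end{equation}
where
\[
\mathcal E_k=\int\E\big[\Phi\cdot(|\mathsf g_x|^2-2e^{2k})\big]\,v(dx).
\]
Here $\mathsf g_x=e^kN_k$ is the gradient at $x$ of the harmonic extension of $X$ from $\partial\D_k$.

\begin{lem}\label{L:energy}
As $k\to\infty$, $\ \mathcal E_k=(\pi\chi-2\pi)I+2\pi\gamma^2\big((k+\tfrac14)\kappa I+\cD\big)+o(1)$.
\end{lem}

\begin{proof}
In the chart at $x$, write $G(y,y')=-\log|y-y'|+H(y,y')$. Up to a radial function of $y$ and the same function of $y'$, the function $H$ is harmonic in each variable. Hence
\[
\E|\mathsf g_x|^2-2e^{2k}=\nabla_1\cdot\nabla_2H(0,0)=:\mathsf h(x).
\]
We have $m(y)=H(y,y)+\sigma(y)$, so $\Delta_gm=4\pi/|M|+2\mathsf h-K$. Integrating over $M$ gives $\int\mathsf h\,dv=\pi\chi-2\pi$.

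Let $\Gamma_k(x,y)=\E[\mathsf g_xX(y)]$. It equals $\nabla_xG(x,y)$ for $y\notin\D_k$, and $e^{2k}y+O(1)$ for $y\in\D_k$. Two Gaussian integrations by parts show that $\E[\Phi\cdot(|\mathsf g_x|^2-\E|\mathsf g_x|^2)]$ equals
\[
\gamma^2\,\E\Big[\int|\Gamma_k(x,y)|^2\Phi'(y)\,\mu(dy)+\iint\Gamma_k(x,y)\cdot\Gamma_k(x,y')\,\Phi''(y,y')\,\mu(dy)\mu(dy')\Big].
\]
By Green's formula,
\begin{align*}
\int|\Gamma_k(x,y)|^2\,v(dx)&=2\pi(k+m(y))+\frac\pi2+o(1),\\
\int\Gamma_k(x,y)\cdot\Gamma_k(x,y')\,v(dx)&\to2\pi G(y,y').
\end{align*}
The first estimate is uniform in $y$. The second integral is dominated by $C\Lg(y,y')$, since $|\Gamma_k(x,y)|\le C/d(x,y)$. We conclude using \eqref{eq:int2} and $\int\Phi'd\mu=\kappa\Phi$.
\end{proof}

\paragraph{The second term.} Let $\cU(z)=\int U_x(z)v(dx)$. Take $z$ real and small, and put $\alpha=\gamma(1+z)$. The Girsanov argument used for the residue at $1$ gives
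\[
\cU(z)=\int e^{\alpha^2m(x)/2}\,\E\big[\Phi_z'(e^{\alpha\gamma G(x,\cdot)}\mu;x)\big]\,v(dx).
\]
We may differentiate under the expectation. Indeed, the derivative in $\alpha$ only inserts an integral of $\Lg^3$ against the normalised shifted measure, which is at most $C\Lambda_\tau$. So it is uniformly integrable by the proof of Lemma \ref{L:basic}.

At $z=0$ we undo the Girsanov transform. Using $\int\Phi_z'd\mu=(\kappa-z)\Phi_z$, we get
\[
\cU(0)=\kappa I,\qquad\cU'(0)=\gamma^2\cD-I-\kappa J .
\]

Next we compute $\omega(0)$. By \eqref{eq:R0},
\[
V_0=\frac{e^2(|N_1|^2-2)-(|N_0|^2-2)}{12\pi Q^2}.
\]
The vector $\sE[N_uh(y)]$ has length $e^{-|u+\log|y||}$. So by Girsanov's theorem,
\[
\sE\big[\mu_h(\D)(|N_u|^2-2)\big]=\gamma^2\int_\D e^{-2|u+\log|y||}dy=\gamma^2e^{-2u}\Big(2\pi u+\frac\pi2\Big).
\]
Hence $\omega(0)=\gamma^2/(6Q^2)$. Since $\eta'(0)=\gamma(Q-\gamma)$ and $\kappa$ is a multiple of $\chi$,
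\begin{equation}\label{eq:second}
\frac{e^{-\eta(z)k}\,\omega(z)\,\cU(z)}{1-e^{-\eta(z)}}=\frac{\gamma^2}{6Q^2}\Big[\frac{\kappa I/z+\gamma^2\cD-I-\kappa J}{\gamma(Q-\gamma)}-k\kappa I\Big]+C_*\chi I+O(z).
\end{equation}

\begin{proof}[End of the proof of Proposition \ref{P:small}]
Add \eqref{eq:first} and \eqref{eq:second}, and use Lemma \ref{L:energy}. The terms linear in $k$ cancel, as they must. The coefficient of $I/z-J$ is
\[
\frac\chi{3\gamma Q}+\frac\chi{6Q(Q-\gamma)}=\frac{2\chi}{3\gamma^2Q(Q-\gamma)}=a_\gamma\chi .
\]
The coefficient of $\gamma^2\cD-I$ is
\[
\frac1{6Q^2}+\frac\gamma{6Q^2(Q-\gamma)}=\frac1{6Q(Q-\gamma)} .
\]
What is left is $(|M|\mathsf r+C_*\chi)I$. Comparing with \eqref{eq:dZ} gives \eqref{eq:laurent}.
\end{proof}

\section{Big loops and proofs of the theorems}\label{S:end}

\subsection{Big loops}

Split $\Hb=\Hb^{\rm small}+\Hb^{\rm big}$ according to \eqref{eq:loop}, and define
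\[
\Bb(z)=\int_0^\infty t^{z-1}\big(\Hb^{\rm big}(t)-1_{\{t>1\}}\big)dt .
\]
For $1<\Re z<1+2\delta$ we then have
\begin{equation}\label{eq:M}
\mathcal M(z):=\E[\Phi\,\Gamma(z)\zeta(z)]=S(z)+\E[\Phi\Bb(z)]-\frac Iz .
\end{equation}
Let $\gamma_E$ be Euler's constant.

\begin{prop}\label{P:big}
The function $\E[\Phi\Bb(z)]$ is holomorphic and bounded on $\Sigma$. Almost surely,
\[
\Bb(0)=-\log\frac{\det'\Delta_g}{|M|}+\gamma_E-|M|\mathsf r+C_*\chi .
\]
\end{prop}

\begin{proof}
\emph{Integrability.} For $t>1$, we have $|\Hb^{\rm big}-1|\le(\Hb-1)+\Hb^{\rm small}$. The first term contributes at most $\zeta(2)$, which is controlled by \eqref{eq:HS}. The second is controlled by the absolute convergence of $S(1+2\delta)$.

The range $t<1$ contributes at most $\cL[(\nu/A)^{-2\delta};\text{big}]$. We apply H\"older's inequality for each duration $T$, using \eqref{eq:int} and Lemma \ref{L:clock}. A bridge of duration $T\le1$ is big with probability at most $Ce^{-c/T}$. So after multiplication by $|\Phi|$, the expectation is at most
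\[
C\int_0^1e^{-c/T}\frac{dT}{T^2}+C\int_1^\infty T^{-2\delta}\frac{dT}T<\infty .
\]

\emph{Comparison with the Riemannian surface.} By \eqref{eq:loop},
\[
\Bb(0)=\lim_{L\to\infty}\big(\cL[\text{big},\ \nu/A\le L]-\log L\big).
\]
Let $\Bb^g$ be defined like $\Bb$, with $T_g/|M|$ in place of $\nu/A$. We show that $\Bb(0)=\Bb^g(0)$.

Fix the field, and let $H_g(T)=\int p_T(x,x)v(dx)$. Under the normalised law of loops of duration $T\ge1$, the first two moments of $\nu$ are
\[
\frac T{H_g(T)}\int p_T(x,x)\,\mu(dx),\qquad\frac T{H_g(T)}\int_0^T\!\iint p_u(x,y)p_{T-u}(x,y)\,\mu(dx)\mu(dy)\,du .
\]
The kernel $p_u$ converges exponentially fast to $1/|M|$, and $\iint\Lg\,d\mu\,d\mu<\infty$. So these moments are $TA/|M|+O(1)$ and $(TA/|M|)^2+O(T)$. Hence $\nu/A-T/|M|$ has second moment $O(T)$.

Consider the big loops for which exactly one of $\nu/A$ and $T_g/|M|$ is at most $L$. By Chebyshev's inequality, their mass is at most
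\[
\cL[\text{big},\ T_g\le1,\ \nu/A>L]+C\int_1^\infty\min\Big(1,\frac T{(T/|M|-L)^2}\Big)\frac{dT}T .
\]
This tends to $0$ as $L\to\infty$, so $\Bb(0)=\Bb^g(0)$.

\emph{The Riemannian value.} Let $\zeta_g$ be the zeta function of $-\frac12\Delta_g$. The analogue of \eqref{eq:M} is
\[
|M|^{-z}\Gamma(z)\zeta_g(z)=S^g(z)+\Bb^g(z)-\frac1z,\qquad S^g(z)=\frac{|M|^{1-z}}\pi\int_0^\infty\sE\big[T_g(e^{-u}\beta)^{z-1}\big]du .
\]
Expanding $T_g$ as in \eqref{eq:w}, we find
\[
S^g(z)=|M|^{1-z}\Big(\frac{K(1-z)\,\sE[T^zw_1]}{2z}+\mathsf r+O(z)\Big)=\frac\chi{6z}-\frac\chi6\log|M|+|M|\mathsf r+C_*\chi+O(z).
\]
The constant term of $|M|^{-z}\Gamma(z)\zeta_g(z)$ is $\zeta_g'(0)-(\chi/6-1)(\log|M|+\gamma_E)$. Since $\zeta'_g(0)=-\log\det'\Delta_g$, the claim follows.
\end{proof}

\subsection{Proofs of Theorems \ref{T:heat}, \ref{T:det} and \ref{T:all}}

\begin{proof}[Proof of Theorem \ref{T:det}]
For $\Re z>1$, the function $\mathcal M$ is holomorphic. Indeed $|\Phi|\zeta(a)$ is integrable for $a$ slightly larger than $1$, and $\lambda_1^{-1}\le\zeta(2)^{1/2}$ has all moments. By \eqref{eq:M} and Propositions \ref{P:small} and \ref{P:big}, $\mathcal M$ extends to $\Sigma$, and near $0$,
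\[
\mathcal M(z)=\frac{(a_\gamma\chi-1)I}z+2\gamma\,\partial_\cc Z_\gamma[F]-\Big(\log\frac{\det'\Delta_g}{|M|}-\gamma_E+C_*\chi\Big)I+O(z).
\]
We have $Z_\gamma[F\zeta(z)]=\mathcal M(z)/(\gamma\Gamma(z))$, $\ 1/\Gamma(z)=z+\gamma_Ez^2+O(z^3)$ and $I=\gamma Z_\gamma[F]$. So $Z_\gamma[F\zeta(z)]$ is regular at $0$, with value $(a_\gamma\chi-1)Z_\gamma[F]$. Its derivative there is
\[
2\,\partial_\cc Z_\gamma[F]-\Big(\log\frac{\det'\Delta_g}{|M|}+C_\gamma\chi\Big)Z_\gamma[F],
\]
where $C_\gamma$ depends only on $\gamma$. This is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:heat}]
On the line $\Re z=1+\delta$, the function $\mathcal M$ decays exponentially because of the factor $\Gamma(z)$. It is $O(|z|^2)$ at infinity throughout $\Sigma$. By the Phragm\'en--Lindel\"of principle, it decays faster than any power, uniformly for $-\delta\le\Re z\le1+\delta$.

We may therefore move the contour in the Mellin inversion formula to $\Re z=-\delta$:
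\[
\E[\Phi\,(\Hb(t)-1)]=\frac1{2\pi i}\int_{\Re z=1+\delta}\mathcal M(z)\,t^{-z}dz=\Big(\frac{c_\gamma}t+a_\gamma\chi-1\Big)I+O(t^\delta).
\]
It remains to take $F=1$ and divide by $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:all}]
The same contour shift, applied to $\mathcal M(z)t^{-z}/z$, gives
\[
Z_\gamma[FW_t]=\Big(\frac{c_\gamma}t-(a_\gamma\chi-1)(\log t+\gamma_E)\Big)Z_\gamma[F]-Z_\gamma[F\log\det]+O(t^\delta),
\]
locally uniformly in $\gamma$. By \eqref{eq:main}, the right-hand side is $2\partial_\cc Z_\gamma[F]+\mathsf k\,Z_\gamma[F]+O(t^\delta)$, where $\mathsf k$ does not depend on $F$. We apply this to $F$ and to $1$. The terms containing $\mathsf k$ cancel in the covariance, and \eqref{eq:cov} follows.

Now let $F_0,\dots,F_{k-1}$ be observables. Their joint cumulant is a polynomial $\mathsf P$ in the moments $\E_\gamma[F_E]$, where $F_E=\prod_{i\in E}F_i$ for $E\subset\{0,\dots,k-1\}$. Adding one more argument to a cumulant amounts to differentiating it under a tilt of the measure. So
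\[
\cum_\gamma\big(F_0,\dots,F_{k-1},\tfrac12W_t\big)=\sum_E(\partial_E\mathsf P)\,\cov_\gamma\big(F_E,\tfrac12W_t\big).
\]
Each $F_E$ is an observable. By \eqref{eq:cov} and the chain rule, this converges locally uniformly to $\partial_\cc\cum_\gamma(F_0,\dots,F_{k-1})$. Take $F_0=F$ and $F_i=\frac12W_{t_i}$. The theorem follows by induction on $k$, since $\partial_\cc$ is continuous on distributions.
\end{proof}

\appendix

\section{Proof of Lemma \ref{L:obs}}\label{A:obs}

The conclusion is stable under sums and products, and it is clear for $f(\bar\mu(u_1),\dots,\bar\mu(u_j))$. It remains to treat $W_t$. By homogeneity, it suffices to consider probability measures $\rho$ and variations of zero total mass.

Let $r_0$ be the kernel $G/\pi$, recentred to have zero $\rho$-mean in each variable. For general $\rho$, the $\lambda_j^{-1}$, $j\ge1$, are by definition the nonzero eigenvalues of $r_0$ on $L^2(\rho)$. Let $f_j$ be the eigenfunctions, extended to $M$ by $f_j=\lambda_j\int r_0f_j\,d\rho$.

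Let $\mathcal C$ be the contour formed by the two rays $\arg w=\pm3\pi/4$, oriented upwards. Since $ue^{-u\lambda}=\frac1{2\pi i}\int_{\mathcal C}e^{uw}(\lambda+w)^{-2}dw$ for $\lambda>0$, we have
\[
W_t=\frac1{2\pi i}\int_{\mathcal C}\mathcal T(w)\Big(\int_t^\infty\frac{e^{uw}}{u^2}du\Big)dw,\qquad\mathcal T(w)=\sum_{j\ge1}(\lambda_j+w)^{-2}.
\]
The inner integral is bounded and decays exponentially in $|w|$. So it is enough to prove the lemma for $\mathcal T(w)$, with bounds of the form $C_\tau(1+|w|)^C[\rho]_\tau^C$ in which the exponents do not depend on $\tau$. We call such a bound \emph{tame}.

We have $\mathcal T(w)=\iint r_w^2\,d\rho\,d\rho$, where
\[
r_w(x,y)=r_0(x,y)-w\sum_{j\ge1}\frac{\lambda_j}{\lambda_j+w}\,\langle r_0(x,\cdot),f_j\rangle\langle r_0(y,\cdot),f_j\rangle .
\]
On $\mathcal C$ the factor $\lambda_j/(\lambda_j+w)$ is bounded. Also
\[
|G(x,y)-G(x',y)|\le C_\tau\,d(x,x')^{\tau/4}\big(d(x,y)^{-\tau/4}+d(x',y)^{-\tau/4}\big).
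\]
So $x\mapsto r_0(x,\cdot)\in L^2(\rho)$ has a tame $C^{\tau/4}$ norm. It follows that $r_w-G/\pi$ has a tame $C^{\tau/4}$ norm on $M^2$.

The kernel $r_w+1/w$ is the Green function of $-\frac12\Delta_g+w\rho$. For a second probability measure $\tilde\rho$, with kernel $\tilde r_w$, the resolvent identity therefore reads
\[
(\tilde r_w-r_w)(x,x')=-\int\big[w\,\tilde r_w(x,y)r_w(y,x')+\tilde r_w(x,y)+r_w(y,x')\big](\tilde\rho-\rho)(dy).
\]
Together with the H\"older bound, this shows that $r_w-G/\pi$ depends continuously on $\rho$, in the uniform norm, on sets where $[\rho]_\tau$ is bounded. It also gives the derivative of $r_w$ along segments. Up to an additive constant,
\[
\mathcal T'(y)=2\int r_w(y,x)^2\rho(dx)-2w\iint r_w(y,x)r_w(x,x')r_w(x',y)\,\rho(dx)\rho(dx').
\]
This is a bounded quadratic form in $r_w(y,\cdot)\in L^2(\rho)$, so its $C^{\tau/4}$ norm is tame.

Differentiating once more gives a finite sum of products of kernels $r_w$ and powers of $w$, with all variables other than $y,y'$ integrated against $\rho$. Each product contains at most two factors $r_w(y,y')$. All the other factors are controlled by H\"older's inequality and $\sup_x\int\Lg(x,\cdot)^qd\rho\le C_{q,\tau}[\rho]_\tau$. Hence $|\mathcal T''|/\Lg^2$ is tame. The same bounds give the uniform integrability needed for continuity. \qed

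\section{Proof of Lemma \ref{L:clock}}\label{A:clock}

Let $\nu_r$ be the clock accumulated by a Brownian motion until it leaves the disc of radius $r\le1/2$ around its starting point. Its annealed negative moments are all finite; see \cite{GRV} or \cite[Corollary 2.6]{BK}. By scaling they are at most polynomial in $1/r$. These facts carry over between the fields we use, which differ locally by smooth functions with Gaussian tails.

By Kac's moment formula, the quenched $q$th moment of $\nu_r$ is at most a constant times
\[
\Big(\sup_y\int\Lg(y,\cdot)\,d\mu\Big)^q\le C\Big(\sum_{k\ge0}\sup_y\mu(B(y,e^{-k}))\Big)^q,
\]
where $\mu$ is restricted to the disc. By (G2), the annealed moments of order $q<n$ are finite.

The first half of a bridge from $x$ to $x$ has bounded density with respect to Brownian motion, uniformly in the duration. So does the time reversal of the second half. Consider a planar bridge of duration $T'$, on the event that its radius lies between $1/(2e)$ and $1/2$. Its clock is at most the sum of the exit clocks of the two halves from radius $1/2$. It is at least the exit clock of one of them from radius $1/(2e)$. The event has probability at most $Ce^{-c(T'+1/T')}$.

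By H\"older's inequality, the integral of $\nu_h^q$ over such loops against $\int\frac{dT'}{2\pi T'}P^{T'}_{0\to0}$ has finite expectation for every $q<n$. This expectation equals $\frac1\pi\int_0^1e^{-\xi(q)u}du\cdot\sE[\nu_h(\beta)^q]$, which proves the first claim.

For the second claim with $T'\le2$, note that one of the two halves of a big loop leaves $\frac12\D$. Now let $T'\ge2$. The clock of a Brownian motion over a unit time interval has all negative moments, uniformly in the starting point. Indeed it is at least $\nu_r$ unless the exit time from radius $r$ exceeds $1$, which has probability at most $Ce^{-c/r^2}$; we sum over dyadic $r$. The first half of the bridge contains $j=\lfloor T'/2\rfloor$ unit intervals, with clocks $\nu^{(1)},\dots,\nu^{(j)}$. By convexity,
\[
\Big(\sum_{i\le j}\nu^{(i)}\Big)^{-q}\le j^{-q-1}\sum_{i\le j}(\nu^{(i)})^{-q}.
\]
Taking expectations finishes the proof. \qed

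\end{document}
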